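\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\artanh}{artanh}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[The Number of Pieces Needed to Cube the Ball]{Mass Transport and the Number of Pieces Needed to Cube the Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two convex bodies of equal volume in $\R^n$ can be cut into finitely many pieces that match up by translations. How many pieces does it take? For a ball and a cube we show that the answer is $(1.5832\ldots)^n$ up to a factor polynomial in $n$, with the base given in closed form. The upper bound uses Borel pieces and translations, while the lower bound allows arbitrary pieces and arbitrary isometries. For any two convex bodies of equal volume, we show that the answer is their covering number up to a factor $C^n$, and that the Rogers--Zong bound for coverings holds for Borel equidecompositions up to a logarithm. The upper bounds all come from a theorem that converts a transport of mass into an exact equidecomposition at little cost.
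\end{abstract}

\maketitle

\section{Introduction and Results}

In 1925 Tarski asked whether a disk can be cut into finitely many sets that reassemble into a square. This is a problem of transport. We seek a bijection between two sets that moves points in only finitely many different ways. Laczkovich solved it, using translations alone, by means of his criterion for a point pattern to be of bounded displacement from a lattice \cite{L90,L92}. Grabowski, M\'ath\'e and Pikhurko \cite{GMP} made the pieces measurable, and Marks and Unger \cite{MU} made them Borel. For convex bodies (compact convex sets with interior) the outcome is

\begin{thm}[Laczkovich, Marks--Unger]\label{old}
If $K,L\subset\R^n$ are convex bodies of equal volume, then $K$ has a finite partition into Borel sets that can be translated to form a partition of $L$.
\end{thm}

Let $p(K,L)$ be the least number of pieces in such a partition. Let $p_*(K,L)\le p(K,L)$ be the least number when arbitrary sets and arbitrary isometries are allowed. Let $N(K,L)$ be the least number of translates of $L$ that cover $K$, so that $N(K,L)\le p(K,L)$. Covering numbers are well understood. Writing $|U|$ for the volume of $U$, we have

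\begin{thm}[Rogers--Zong \cite{RZ}]\label{RZ}
For convex bodies $K,L\subset\R^n$,
$$N(K,L)\le (n\log n+n\log\log n+5n)\,|K-L|/|L|.$$
\end{thm}

Much less is known about $p(K,L)$. The original proofs of Theorem \ref{old} use an enormous number of pieces even in the plane, where Marks and Unger have since announced that 9216 pieces suffice to square the circle \cite{MU25}. We know of no earlier determination of how the number grows with the dimension, or with the shapes of the bodies. In this paper we consider three questions.
\begin{enumerate}
\item How many pieces are needed to turn a ball in $\R^n$ into a cube?
\item How many can be saved by using rotations and non-measurable sets, as in the Banach--Tarski paradox?
\item For general $K$ and $L$, how much larger than $N(K,L)$ can $p(K,L)$ be?
\end{enumerate}

Throughout, $n\ge2$, logarithms are natural, and $C$ denotes an absolute constant whose value may change from line to line. Put
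$$ q=\frac12\left(1-\sqrt{1-\frac{2}{\pi e}}\right),\qquad
\lambda=2q^q(1-q)^{1-q}=1.5832\ldots. $$
The first two questions are answered, up to a polynomial factor, by

\begin{thm}\label{Thm1}
If $B$ and $Q$ are a closed ball and a closed cube of equal volume in $\R^n$, then
$$ n^{-C}\lambda^n\ \le\ p_*(B,Q)\ \le\ p(B,Q)\ \le\ n^{C}\lambda^n. $$
\end{thm}

The lower bound merely counts the copies of $B$ that are needed to cover the $2^n$ vertices of $Q$. So, up to a polynomial factor, the vertices are the only obstruction. For the third question we prove

\begin{thm}\label{Thm2}
Let $K,L\subset\R^n$ be convex bodies of equal volume, and let $W=|K-L|/|L|$. Then
\begin{enumerate}
\item $p(K,L)\le C\,(n\log n+\log W)\,W$, and
\item $N(K,L)\le p(K,L)\le C^n N(K,L)$.
\end{enumerate}
\end{thm}

When $W\le n^{O(n)}$, the first bound is that of Theorem \ref{RZ} up to a constant. The second gives the order of magnitude of $p(K,L)$ in each fixed dimension, uniformly over all pairs of bodies.

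We work with transport densities $b(x,y)$, as Kelly and Sadun \cite{KS} do for mass distributions on tilings. They ask when a transport can be made pattern equivariant, and they locate the obstruction in a cohomology class. We ask when a transport can be made into a bijection with few displacements. Here too the obstruction is removed by writing a function as a bounded coboundary. The number of displacements is then governed by the integral of a function $w$ with $b(x,y)\le w(y-x)$.

\begin{thm}\label{Thm3}
Let $K,L\subset\R^n$ be convex bodies of volume $1$. Let $b:K\times L\to[0,\infty)$ and $w:\R^n\to[0,A]$ be Borel, with $A\ge1$, $W=\int w<\infty$ and $b(x,y)\le w(y-x)$. Suppose that
\begin{itemize}
\item[(a)] for every $x\in K$ and $y\in L$, the integrals $\int_L b(x,y')\,dy'$ and $\int_K b(x',y)\,dx'$ are within $1/30$ of $1$, and
\item[(b)] $\iint_{X\times Y}b\le\frac34 s$ for all Borel $X\subset K$, $Y\subset L$ with $|X|,|Y|\le s\le\frac35$.
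\end{itemize}
Then $p(K,L)\le C\,\big(n\log(nA)+\log W\big)\,W$.
\end{thm}

Note that the transport need only be approximate, while the resulting equidecomposition is exact.

In Section \ref{Background} we collect the results that we use on flows, random matrices, convex bodies and entropy. In Section \ref{Lattice} we prove Theorem \ref{Thm3} and deduce Theorem \ref{Thm2}. In Section \ref{Ball} we build an efficient transport between the ball and the cube, and prove Theorem \ref{Thm1}.

\section{Background}\label{Background}

A {\em flow} on a graph is an antisymmetric function on the oriented edges. Its {\em divergence} at a vertex is the sum of its values on the outgoing edges. Given a free Borel action of $\Z^k$ with $k\ge2$, join each point $x$ to the points $\gamma\cdot x$ with $\|\gamma\|_\infty=1$.

\begin{thm}[{\cite[Lemma 5.4]{MU}}]\label{round}
If a Borel flow on this graph has integer divergence, then there is an integer-valued Borel flow with the same divergence that differs from it by at most $3^k$ on each edge.
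\end{thm}

We can reroute the flow on each diagonal edge along the path that changes the coordinates one at a time, in order. Each standard edge lies on at most $3^k$ such paths. So the theorem also holds for the graph given by the standard generators of $\Z^k$, with $9^k$ in place of $3^k$.

\begin{thm}[Matrix Bernstein inequality {\cite[Theorem 1.6]{Tropp}}]\label{bern}
Let $Z_t$ be finitely many independent random $k_1\times k_2$ real matrices, of mean zero and operator norm at most $R$. If $\sum\E Z_tZ_t^T$ and $\sum\E Z_t^TZ_t$ have norm at most $\sigma^2$, then $\|\sum Z_t\|\ge\eps$ with probability at most $(k_1+k_2)\exp\big(-\eps^2/(2\sigma^2+2R\eps/3)\big)$.
\end{thm}

\begin{thm}[Milman; see \cite{MP} for non-symmetric bodies]\label{milman}
For every convex body $K\subset\R^n$ there is an ellipsoid $E$ of the same volume with $N(K,E)\le C^n$ and $N(E,K)\le C^n$.
\end{thm}

For entropy see \cite{CT}. We write $H$ for discrete entropy, $h$ for differential entropy, and $I(\cdot\,;\cdot)$ for mutual information. We set $h=-\infty$ when there is no density. The {\em entropy power} of a real random variable $Y$ is $\cN(Y)=e^{2h(Y)}/(2\pi e)$. It is at most the variance, with equality for Gaussians. The entropy power inequality says that $\cN(Y+Z)\ge\cN(Y)+\cN(Z)$ for independent $Y$ and $Z$. We have $h(Y)\le-\E\log f(Y)$ for every probability density $f$. If $Y$ takes values in $[-1,1]$, the Donsker--Varadhan formula \cite[Section 6.2]{DZ} gives
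\begin{equation}\label{DV}
h(Y)=\inf_f\big(-\E\log f(Y)\big),
\end{equation}
where $f$ ranges over the positive continuous probability densities on $[-1,1]$.

A random sign with mean $u$ has entropy $\log2-\Phi(u^2)$, where
$$\Phi(z)=\sum_{k\ge1}\frac{z^k}{2k(2k-1)},\qquad 0\le z\le1.$$
All derivatives of $\Phi$ are positive. In particular $\Phi(z)\ge z/2$, and $\Phi(tz)\le t\Phi(z)$ for $0\le t\le1$. We fix the constants
$$D=\frac2{\pi e}=0.234199\ldots,\qquad z_0=1-D,\qquad
\kappa=\Phi(z_0)=\log\lambda=0.45949\ldots,$$
and note that $\Phi'(z_0)=0.7738\ldots$ and $e^{2\kappa}=2.5067\ldots$.

\section{The Lattice Picture}\label{Lattice}

The idea is to match $K$ to $L$ separately on each coset of a fine lattice $\Lambda$. A coset need not contain equally many points of $K$ and $L$, and the difference is a function on the torus $\R^n/\Lambda$. We first show that such a function is the coboundary of a small integer cochain. The averaging over dyadic scales follows \cite{MU}.

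\begin{prop}\label{cobound}
Let $f:\R^n/\Z^n\to\Z$ be a bounded Borel function of mean zero, with total variation at most $V$ on every circle parallel to a coordinate axis. Then there are vectors $\alpha_1,\dots,\alpha_{2n}$, each parallel to an axis, and Borel functions $F_s:\R^n/\Z^n\to\Z$, such that for every $u$
$$f(u)=\sum_{s=1}^{2n}\big(F_s(u)-F_s(u-\alpha_s)\big),\qquad |F_s(u)|\le CV+81^n.$$
\end{prop}

\begin{proof}
Take $\beta_1,\beta_2\in\R/\Z$ at random. For each integer $j\ne0$ and each $\ell\ge2$, the sum $\sum_{0\le k<\ell}e^{2\pi ijk\beta_1}$ has expected modulus $O(\log\ell)$. By the Erd\H os--Tur\'an inequality \cite{KN}, the points $k_1\beta_1+k_2\beta_2$ with $0\le k_1,k_2<\ell$ have expected discrepancy $O(\ell^{-2}\log^3\ell)$. We may therefore fix $\beta_1,\beta_2$ once and for all so that this discrepancy is at most $C\ell^{-3/2}$ for $\ell=1,2,4,\dots$, and so that $1,\beta_1,\beta_2$ are rationally independent.

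Let $g$ be a function on the circle with mean zero and variation at most $V$. Put $\tau_rg(x)=g(x-\beta_r)$ and $g_\ell=\ell^{-2}\sum_{0\le k_1,k_2<\ell}\tau_1^{k_1}\tau_2^{k_2}g$. By Koksma's inequality \cite{KN}, $|g_\ell|\le CV\ell^{-3/2}$ everywhere. Also
$$g_\ell-g_{2\ell}=\tfrac12(1-\tau_1^\ell)g_\ell+\tfrac14(1-\tau_2^\ell)(1+\tau_1^\ell)g_\ell .$$
Write $1-\tau_r^\ell=(1-\tau_r)\sum_{k<\ell}\tau_r^k$ and sum over $\ell=1,2,4,\dots$. This gives $g=(1-\tau_1)G_1+(1-\tau_2)G_2$, where $G_1$ and $G_2$ are uniformly convergent series in the translates of $g$, bounded by $CV$.

Now let $f_0=f$, and let $f_i$ be the average of $f_{i-1}$ over the $i$-th coordinate, so that $f_n=0$. On each circle in the $i$-th direction, $f_{i-1}-f_i$ has mean zero and variation at most $V$. Applying the last paragraph on these circles gives the required formula with real Borel functions $|F_s|\le CV$, the $\alpha_s$ being the vectors $\beta_re_i$. These vectors generate a free action of $\Z^{2n}$, and we regard $F_s(u)$ as a flow from $u$ to $u+\alpha_s$. Theorem \ref{round} and the remark after it make the flow integral.
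\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Put $\eps=1/30$.

{\em Step 1: The lattice.} We have $\int w(t)\,|K\cap(L-t)|\,dt\ge\iint b\ge1/2$. After translating $L$ we may thus assume that $|K\cap L|\ge1/(2W)$. By John's theorem, $K\cap L$ contains a parallelepiped $\Pi$ of volume at least $n^{-2n}/(2W)$. After a volume-preserving affine change of coordinates, $\Pi=[-\rho,\rho]^n$. Let $\delta=c_0/(n^2A)$, where $c_0$ is a sufficiently small absolute constant, and put
$$\Lambda=\delta\rho\,\Z^n,\qquad G=[0,\delta\rho)^n,\qquad \nu=1/|G|.$$
Then
\begin{equation}\label{nu}
\nu\ge\delta^{-n},\qquad \log\nu\le C\big(n\log(nA)+\log W\big).
\end{equation}
We identify $i\in\Lambda$ with the {\em cell} $G+i$. Let $\mathcal I$ and $\mathcal J$ be the sets of cells that meet $K$ and $L$, respectively. Such a cell is {\em interior} if it lies in the body in question, and is a {\em boundary} cell otherwise. Two points of a cell differ by an element of $\delta\Pi\subset\delta K\cap\delta L$. Hence the boundary cells of $K$ lie in $(1+\delta)K\setminus(1-\delta)K$, and there are at most $3n\delta\nu$ of them. The same holds for $L$.

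For $u\in G$, let $\mathcal I(u)=\{i:i+u\in K\}$ and $\mathcal J(u)=\{j:j+u\in L\}$. The function $f(u)=\#\mathcal I(u)-\#\mathcal J(u)$ has mean zero, since $|K|=|L|$. It is a constant plus a signed sum of at most $6n\delta\nu$ indicator functions of convex subsets of $G$. We apply Proposition \ref{cobound} on $\R^n/\Lambda$ with $V=12n\delta\nu$. For small $c_0$ we have $81^n\le\delta^{1-n}\le\delta\nu$. So the functions $F_s$ are bounded by an integer $F\le Cn\delta\nu$, where $C$ does not depend on $c_0$.

\smallskip
{\em Step 2: A transport between cells.} Extend $b$ by zero and define
$$\pi_0(i,j)=\nu\int_{G+i}\int_{G+j}b(x,y)\,dy\,dx,\qquad
w_0(t)=\nu\int_G\int_{G+t}w(y-x)\,dy\,dx.$$
Then $\pi_0(i,j)\le w_0(j-i)\le A/\nu$ and $\sum_{t\in\Lambda}w_0(t)=W$.

Let $i$ be a boundary cell of $K$, and pick $x\in K$ in that cell. The union $L_0$ of the interior cells of $L$ contains $(1-\delta)L$. So $L_0-x'\supset(1-2\delta)L-x$ for every $x'\in G+i$, and by (a),
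$$\sum_{j\ \rm interior}w_0(j-i)\ \ge\ \int_Lw(y-x)\,dy-2n\delta A\ \ge\ \frac12.$$
The same holds with the roles of $K$ and $L$ reversed.

We define a matrix $\pi$ on $\mathcal I\times\mathcal J$. If both cells are interior, let $\pi=\pi_0$. If both are boundary cells, let $\pi=0$. In each boundary row or column, let the remaining entries be proportional to $w_0(j-i)$, with sum $1$. Then
\begin{equation}\label{dom}
\pi(i,j)\le2w_0(j-i)\le2A/\nu.
\end{equation}
Call a set of at most $\eps\nu/(2A)$ cells {\em thin}. A thin set of columns contributes at most $\eps$ to any row sum of $\pi$ or $\pi_0$, and likewise with rows and columns exchanged. For small $c_0$, every set of at most $3n\delta\nu+4nF$ cells is thin.

\smallskip
{\em Step 3: Reserved pairs.} We reserve $4nF$ pairs $(i,j)$ of interior cells, with all the $i$'s distinct and all the $j$'s distinct. We do this greedily. Until we are done, the boundary and reserved cells form a thin set on each side. So the pairs of unreserved interior cells have total $\pi_0$-mass at least $\nu/2$. Since $\sum w_0=W$, at least $\nu/(2W)$ of these pairs have the same difference $j-i$. We reserve all of those, or as many as are still needed. In the end the reserved pairs have at most $1+W$ distinct differences.

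Call a cell {\em ordinary} if it is interior and not reserved. Write $\pi(X,Y)$ for the sum of $\pi$ over $X\times Y$. By (a), (b) and thinness:
\begin{itemize}
\item Every row or column of $\pi$ has total sum at most $2$, and has sum at least $1-2\eps$ over the ordinary cells.
\item If $\#X,\#Y\le k\le\frac35\nu$, then $\pi(X,Y)\le(\frac34+2\eps)k$.
\end{itemize}

\smallskip
{\em Step 4: Choosing the translations.} Let $M=C\log\nu$ with $C$ large. Form a random set $T$ by including each $t\in\mathcal J-\mathcal I$ independently with probability $\theta(t)=\min(1,2Mw_0(t))$. With probability at least $1/2$ we have $\#T\le4MW$. Let $\pi'(i,j)=\pi(i,j)/\theta(j-i)$ if $j-i\in T$, and let $\pi'(i,j)=0$ otherwise.

We have $\pi'-\pi=\sum_tZ_t$, where $Z_t$ is supported on the entries with $j-i=t$. The $Z_t$ are independent with mean zero, and $Z_t=0$ when $\theta(t)\in\{0,1\}$. Each has at most one nonzero entry in any row or column. By \eqref{dom}, the $(i,j)$ entry has modulus at most $1/M$ and variance at most $\pi(i,j)/M$. So Theorem \ref{bern} applies with $R=1/M$ and $\sigma^2=2/M$. It applies with the same parameters, for $1\times1$ matrices, to the sum of any one row or column over the ordinary cells. There are at most $3\nu$ rows and columns in all. We can therefore fix $T$ so that $\#T\le4MW$, so that $\|\pi'-\pi\|\le\eps$, and so that every row and column of $\pi'$ has sum at least $1-3\eps$ over the ordinary cells.

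Suppose that $\mathcal I'\subset\mathcal I$ and $\mathcal J'\subset\mathcal J$ have the same cardinality and contain all the ordinary cells. We claim that there is a bijection $\mathcal I'\to\mathcal J'$ whose displacements lie in $T$. If not, Hall's theorem gives $X\subset\mathcal I'$ and $Y\subset\mathcal J'$ with $(Y-X)\cap T=\emptyset$ and $\#X+\#Y=\#\mathcal I'+1$. By symmetry we may assume that $k=\#X\le\#Y$, and then $1\le k\le\frac35\nu$. The set $Y'=\mathcal J'\setminus Y$ has $k-1$ elements, and
$$(1-3\eps)k\ \le\ \pi'(X,Y')\ \le\ \pi(X,Y')+\eps k\ \le\ (\tfrac34+3\eps)k.$$
This says that $0.9\le0.85$, which proves the claim.

\smallskip
{\em Step 5: The bijection.} Divide the reserved pairs into $4n$ lists of length $F$, labeled $(s,\pm)$. For $u\in G$ and $1\le s\le2n$, let $u'\in G$ be congruent to $u+\alpha_s$ modulo $\Lambda$. If $F_s(u)>0$, send $i+u\in K$ to $j+u'\in L$ for each of the first $F_s(u)$ pairs in the list $(s,+)$. If $F_s(u)<0$, send $i+u'$ to $j+u$ for each of the first $|F_s(u)|$ pairs in the list $(s,-)$. This is a Borel injection from part of $K$ into $L$. For each $s$ the vector $u'-u$ takes two values, so the injection uses at most $8n(1+W)$ translations.

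In the coset $u+\Lambda$, the number of points of $K$ used so far, minus the number of points of $L$ used so far, is $\sum_s(F_s(u)-F_s(u-\alpha_s))=f(u)$. The unused points are thus indexed by sets $\mathcal I'\subset\mathcal I(u)$ and $\mathcal J'\subset\mathcal J(u)$ to which the claim applies. There are finitely many possible pairs $(\mathcal I',\mathcal J')$, and we fix one bijection for each. The result is a Borel bijection $K\to L$ with at most $4MW+8n(1+W)$ displacements. The theorem follows from \eqref{nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Statement 1: Scale so that $|K|=|L|=1$. Apply Theorem \ref{Thm3} with $b=1$ and with $w$ the indicator function of $L-K$.

\smallskip
Statement 2: Both $p$ and $N$ are submultiplicative along chains of sets, and $p$ is symmetric. Choose affine coordinates in which the ellipsoids that Theorem \ref{milman} assigns to $K$ and $L$ are both aligned with the axes. A ball and a cube of equal volume cover one another with $C^n$ translates, so we may replace the ellipsoids by axis-parallel boxes $P_K$ and $P_L$ of the same volume. Since $|K-P_K|\le2^nN(K,P_K)|P_K|$, Statement 1 gives $p(K,P_K)\le C^n$. Likewise $p(L,P_L)\le C^n$. Moreover $N(P_K,P_L)\le C^nN(K,L)$.

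Let $P_K$ and $P_L$ have sides $a_i$ and $a_i'$. Since $\prod a_i=\prod a_i'$, there are integers $k_i$ with sum zero and $|k_i-\log_2(a_i/a_i')|<1$. Let $P$ be the box with sides $2^{-k_i}a_i$. Then $|P-P_L|\le3^n|P_L|$, so $p(P,P_L)\le C^n$. The half-open versions of $P_K$ and $P$ are disjoint unions of the same number of translates of one smaller box. That number is
$$\prod_i\max(1,2^{k_i})\ \le\ 2^n\prod_i\max(1,a_i/a_i')\ \le\ 2^nN(P_K,P_L),$$
the last inequality coming from a comparison of volumes. Finally, $[0,1]$ becomes $[0,1)$ with three Borel pieces, by shifting a half-orbit of an irrational rotation. So a closed box becomes half-open with $3^n$ pieces. Multiplying these bounds gives the result.
\end{proof}

\section{Theorem \ref{Thm1}}\label{Ball}

Let $Q=[-1,1]^n$, and let $B$ be the ball of volume $2^n$ centered at the origin. By Stirling's formula its radius $r$ satisfies
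$$Dn\le r^2\le Dn+C\log n.$$
In view of Theorem \ref{Thm2}, we may assume that $n$ is large.

We begin with the lower bound. Suppose that some ball of radius $r$ contains exactly $k\ge1$ vertices of $Q$, and let $S$ be one of them, chosen uniformly at random. Then $\sum_i(1-(\E S_i)^2)=\E\|S-\E S\|^2\le r^2$. Since $\Phi$ is convex and increasing,
$$\log k\le\sum_iH(S_i)\le n\log2-n\Phi(1-r^2/n)\le n\log2-\kappa n+C\log n.$$
Every piece of $Q$ lies in a ball of radius $r$, so $p_*(B,Q)\ge n^{-C}\lambda^n$.

For the upper bound we construct a transport. A typical point of $Q$ has $\|y\|^2\approx n/3$, and can be spread almost uniformly over $B$. The difficulty lies with the points of larger norm. They occupy little volume, but each of them must be sent into $B$, and their images must not pile up anywhere. Say that a Borel set $E\subset Q$, depending on $n$, can be {\em absorbed} if there are nonnegative Borel functions $b$ on $B\times E$ and $w$ on $\R^n$ such that
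\begin{gather*}
\int_Bb(x,y)\,dx=1\ \hbox{ for all }y\in E,\qquad
\sup_{x\in B}\int_Eb(x,y)\,dy\to0\ \hbox{ as }n\to\infty,\\
b(x,y)\le w(y-x),\qquad \int w\le n^C\lambda^n,\qquad \sup w\le n^{Cn}.
\end{gather*}

Near the vertices there is no exponential room to spare, so we treat that region directly.

\begin{prop}\label{near}
For some $\eps_0>0$, the set $\{y\in Q:\|y\|^2>(1-\eps_0)n\}$ can be absorbed.
\end{prop}

\begin{proof}
The set is covered by the shells $Pn<\|y\|^2\le Pn+1$, where $P=1-\eps$ and $\eps\le2\eps_0$ is a positive multiple of $1/n$. Fix a shell. Define $c>0$ by $P-c^2P^2=D-\eps/100$, and put $m=cP$. Then $c^2=z_0+(2z_0-0.99)\eps+O(\eps^2)$. For small $\eps_0$ it follows that $c\le0.9$, that $2mc>1$, and that
$$P\,\Phi(c^2)\le\kappa-0.03\,\eps.$$
For $y$ in the shell let $\Sigma_y=\{S\in\{\pm1\}^n:\langle y,S\rangle\ge c\|y\|^2\}$. Each $S\in\Sigma_y$ satisfies
\begin{equation}\label{close}
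\|y-mS\|^2\le(1-2mc)\|y\|^2+m^2n\le(D-\eps/100)n.
\end{equation}

We claim that $\#\Sigma_y\ge n^{-C}2^n\lambda^{-n}$. Choose independent signs $S_i$ with means $cy_i$. The probability of a given outcome $S$ is $2^{-n}e^{\iota}$, where $\iota=\sum\log(1+cy_iS_i)$. We have
$$\E\iota=\sum\Phi(c^2y_i^2)\le\|y\|^2\Phi(c^2)\le(\kappa-0.03\eps)n+1.$$
Put $U=\langle y,S\rangle-c\|y\|^2$ and $\gamma_i=\artanh(cy_i)-y_i\artanh c$. Then
$$\iota-\E\iota=U\artanh c+\sum\gamma_i(S_i-cy_i).$$
Since $|\gamma_i|\le C(1-y_i^2)$, we have $\sum\gamma_i^2\le C\eps n$. By Hoeffding's inequality, the last sum is at most $C\sqrt{\eps n\log n}$ except with probability $1/n$. The variable $U$ has mean zero and variance between $n/10$ and $n$. By the Berry--Esseen theorem, $0\le U\le C$ with probability at least $2/\sqrt n$, for a suitable $C$. So with probability at least $1/\sqrt n$ we have both $S\in\Sigma_y$ and
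$$\iota\le\kappa n-0.03\eps n+C+C\sqrt{\eps n\log n}\le\kappa n+C\log n.$$
This proves the claim.

Now choose $S$ uniformly from $\Sigma_y$. Then choose $Z$ uniformly from the part of $[-3\eps,3\eps]^n$ where $\langle y-mS,Z\rangle\le0$, which is at least half of that cube. Let $b(\cdot,y)$ be the density of $y-mS+Z$. By \eqref{close} this point lies in $B$, provided that $\eps\le1/900$. If $g$ is the uniform density on $[-3\eps,3\eps]^n$, then the claim gives
$$b(x,y)\le 2n^C\lambda^n\,2^{-n}\sum_{S\in\{\pm1\}^n}g(x-y+mS).$$
The right side is a function of $y-x$, with integral $2n^C\lambda^n$ and supremum at most $n^{Cn}$. The shell lies in $\{y\in Q:\sum(1-|y_i|)\le\eps n\}$, so its volume is at most $2^n(\eps n)^n/n!\le(2e\eps)^n$. Since $b\le2(6\eps)^{-n}$, the integral of $b(x,\cdot)$ over the shell is at most $2(e/3)^n$. We finish by summing over the shells, of which there are at most $n$.
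\end{proof}

The intermediate region reduces to a statement about one coordinate. Its three inequalities will say, respectively, that points land in $B$, that they do not pile up, and that few translations are used. The random variables are combinations of the binary and Gaussian test channels of rate distortion theory \cite{CT}.

\begin{prop}\label{oneD}
Let $Y$ be a symmetric random variable in $[-1,1]$ with $1/3<\E Y^2<1$. Then there are $a,c,m\in[0,1]$ and $v>0$ with the following property. Let $S$ be a random sign with $\E[S\mid Y]=cY$, let $Z$ be an independent centered Gaussian of variance $v$, and let $X=a(Y-mS)+Z$. Then
$$\E X^2<D,\qquad h(X)>h(Y),\qquad I(Y;Y-X)<\kappa.$$
\end{prop}

\begin{proof}
Write $P=\E Y^2=1-\eps$ and $\cN=\cN(Y)$. We always take $m=cP$, so that
$$D_0:=\E(Y-mS)^2=P-c^2P^2,\qquad \E X^2=a^2D_0+v.$$
We will arrange that $a^2D_0+v=D$ and that the other two inequalities hold strictly. The estimates below are continuous in $v$, so a slight decrease of $v$ then completes the proof.

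{\em The information.} Let $I_0=I(Y;S)=\E\Phi(c^2Y^2)\le P\Phi(c^2)$. We have $Y-X=mS+(1-a)(Y-mS)-Z$. Since Gaussians maximize entropy,
\begin{equation}\label{rate}
I(Y;Y-X)\le I_0+I(Y;Y-X\mid S)\le P\Phi(c^2)+\tfrac12\log(1+\chi),
\end{equation}
where $\chi=(1-a)^2D_0/v$.

{\em The entropy of $X$.} If $\cN=0$ there is nothing to check, so suppose that $\cN>0$. When $c=0$, the entropy power inequality shows that $h(X)>h(Y)$ as soon as
\begin{equation}\label{ent0}
v>(1-a^2)\cN.
\end{equation}
When $m>1/2$ we argue differently. Let $\sigma$ be the sign of $Y$, which is independent of $\sigma X$. The variable $\sigma(Y-mS)=|Y|-m\sigma S$ lies in $[-m,1-m]$ or in $[m,1+m]$ according to the value of $\sigma S$. These intervals are disjoint, so its entropy is $h(|Y|)+H(\sigma S\mid|Y|)=h(Y)-I_0$. Hence $\cN(\sigma X)\ge v+a^2e^{-2I_0}\cN$. Next, $\E\sigma X=a(1-c^2P)\,\E|Y|\ge aD_0$. By the Cauchy--Schwarz inequality,
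$$h(X)-h(\sigma X)=I(\sigma;X)\ge\tfrac12\E\big(\E[\sigma\mid X]^2\big)\ge\frac{(\E\sigma X)^2}{2\,\E X^2}\ge\frac{a^2D_0^2}{2D}.$$
So for $m>1/2$ it is enough that
\begin{equation}\label{ent1}
v>\big(e^{-a^2D_0^2/D}-a^2e^{-2I_0}\big)\,\cN.
\end{equation}

{\em The entropy of $Y$.} Pinsker's inequality, relative to the uniform distribution, gives $h(Y)\le\log2-2(P-\frac13)^2$. That is,
\begin{equation}\label{N0}
\cN\le De^{-4(P-1/3)^2}.
\end{equation}
For another bound, let $J(t)=t\int_{-1}^1e^{-t(1-y^2)}dy$. Then $J(9/4)=1.2847\ldots<9/7$ and $J'=1-J+J/(2t)$. This derivative is negative whenever $J=9/7$ and $t>9/4$, so $J(t)\le9/7$ for all $t\ge9/4$. Comparing $Y$ with the density proportional to $e^{-(1-y^2)/\eps}$ gives $h(Y)\le1+\log(\eps J(1/\eps))$. Hence
\begin{equation}\label{N1}
\cN\le\frac{e}{2\pi}\Big(\frac97\Big)^2\eps^2\le0.716\,\eps^2\qquad\hbox{when }P\ge5/9.
\end{equation}

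\smallskip
{\em Case 1: $1/3<P\le5/9$.} Take $c=0$, $a=(3P-1)/2\le1/3$ and $v=D-a^2P$. By \eqref{N0}, $\cN\le De^{-16a^2/9}\le D(1-1.6a^2)$. Thus $(1-a^2)\cN\le D(1-2.42a^2)$. This is less than $v$, because $2.42D>5/9$, so \eqref{ent0} holds. Moreover
$$P\big((1-a)^2+1.5a^2\big)=\tfrac13(1-1.5a^2+5a^3)<0.34<1.5D.$$
This says that $\chi<1.5$, so \eqref{rate} is less than $\frac12\log2.5<\kappa$.

\smallskip
{\em Case 2: $5/9<P<0.7$.} Choose $c$ so that $D_0=1/4$. Then $m^2=P-1/4>1/4$ and $1-c^2=(1-1/(2P))^2\le4/49$. Let $v$ be the affine function of $P$ that equals $0.085$ at $P=5/9$ and $0.03$ at $P=0.7$, and let $a^2=4(D-v)$.

Since $\log2-\Phi(45/49)=0.1013\ldots$, convexity gives $\Phi(z)\le\log2-1.24(1-z)$ on $[45/49,1]$. Therefore
$$I_0\le P\Phi(c^2)\le1.24-0.5468P-0.31/P\le0.415.$$
The quantity $\chi=(\frac12-\sqrt{D-v})^2/v$ is convex in $P$, being the square of a positive convex function divided by a positive affine function. It is at most $0.1522$ at $P=5/9$ and at most $0.0772$ at $P=0.7$, so $\chi\le0.0772+0.52(0.7-P)$. The tangent line at $\chi=0.1$ gives $\frac12\log(1+\chi)\le0.0023+\chi/2.2$. Hence \eqref{rate} is at most
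$$1.4433-0.7838P-0.31/P\ \le\ 1.4433-2\sqrt{0.7838\cdot0.31}\ <\ 0.458\ <\ \kappa.$$
Since $e^{-2I_0}\ge0.436$, the right side of \eqref{ent1} is at most
$$0.716\,(1-P)^2\,\big(e^{-(D-v)/(4D)}-1.744(D-v)\big).$$
This is a product of positive, decreasing, convex functions of $P$, so it is convex. It is less than $0.084$ at $P=5/9$ and less than $0.029$ at $P=0.7$. Thus \eqref{ent1} holds.

\smallskip
{\em Case 3: $0<\eps\le0.3$.} Choose $c$ so that $D_0=D$. Then $m^2=P-D>1/4$. Take $v=0.34\eps^2$ and $a^2=1-v/D\ge0.869$. We have $c^2=z_0+u$, where
$$Pu=\eps\,(2z_0-1-D\eps/P),\qquad 0\le u\le0.185.$$
The ratio $(\Phi(z_0+u)-\kappa-\Phi'(z_0)u)/u^2$ increases with $u$, and $\Phi(z_0+0.185)=0.62614\ldots$. It follows that $\Phi(c^2)\le\kappa+0.774u+0.69u^2$. With $t=\eps/P\in[0,3/7]$ we have
$$Pu\le0.5317\eps-0.234(\eps^2+\eps^3),\qquad
Pu^2=\eps^2(2z_0-1-Dt)^2(1+t)\le0.285\eps^2.$$
Hence
$$P\Phi(c^2)\le\kappa-0.0479\eps+0.016\eps^2-0.181\eps^3.$$
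Also $\chi=v/(D(1+a)^2)\le0.39\eps^2$. So \eqref{rate} is at most
$$\kappa-\eps\,(0.0479-0.211\eps+0.181\eps^2).$$
The quadratic factor decreases on $[0,0.3]$ and is positive at $0.3$, so this is less than $\kappa$. In particular $I_0<\kappa$, and the right side of \eqref{ent1} is at most
$$0.716\,\eps^2\,\big(e^{-0.869D}-0.869e^{-2\kappa}\big)<0.337\,\eps^2<v.\qedhere$$
\end{proof}

\begin{prop}\label{middle}
The set $\{y\in Q:0.34n<\|y\|^2\le(1-\eps_0)n\}$ can be absorbed.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the weakly compact set of symmetric probability measures on $[-1,1]$ with second moment in $[0.34,1-\eps_0]$. Each $y$ in our set gives a measure $\mu_y=\frac1{2n}\sum_i(\delta_{y_i}+\delta_{-y_i})$ in $\mathcal M$. Borel subsets and finite unions of sets that can be absorbed can also be absorbed. So it suffices to find, for each $\mu\in\mathcal M$, an open neighborhood $\mathcal U$, independent of $n$, such that $\{y:\mu_y\in\mathcal U\}$ can be absorbed.

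Apply Proposition \ref{oneD} to a variable $Y$ with law $\mu$. Let $k(x\mid y)$ be the conditional density of $X$ given $Y=y$, and let $g$ be the density of $Y-X$. By \eqref{DV} there is a positive continuous density $f$ on $[-1,1]$ with $-\E\log f(Y)<h(X)$. By symmetry and the concavity of the logarithm, we may take $f$ to be even. Put $\tilde f(x)=\int k(x\mid y)f(y)\,dy$, and define
$$\xi_1(x,y)=x^2,\qquad \xi_2(x,y)=\log\frac{k(x\mid y)}{g(y-x)},\qquad \xi_3(x,y)=\log\frac{\tilde f(x)}{f(y)}.$$
Then $\E\xi_1(X,Y)<D$ and $\E\xi_2(X,Y)=I(Y;Y-X)<\kappa$. Since $\E\log\tilde f(X)\le-h(X)$, we also have $\E\xi_3(X,Y)<0$.

The densities $k(\cdot\mid y)$, $g$ and $\tilde f$ are mixtures of Gaussians with variance $v$ and bounded means. Thus $\xi_j=O(1+x^2)$, uniformly in $y$. When $x$ has density $k(\cdot\mid y)$, the variance of $\xi_j(x,y)$ is therefore bounded, and its mean is a continuous even function of $y$.

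For $x\in\R^n$ and $y\in Q$, write $\mathbf k(x\mid y)=\prod k(x_i\mid y_i)$, and define $\mathbf g$, $\mathbf f$, $\tilde{\mathbf f}$ similarly. By Chebyshev's inequality, there are $\eta>0$ and a neighborhood $\mathcal U$ of $\mu$ such that, when $n$ is large and $\mu_y\in\mathcal U$, the set of $x$ satisfying
$$\|x\|^2\le Dn,\qquad \mathbf k(x\mid y)\le\lambda^n\mathbf g(y-x),\qquad \tilde{\mathbf f}(x)\le e^{-\eta n}\mathbf f(y)$$
has probability at least $1/2$ under $\mathbf k(\cdot\mid y)$. Let $b(\cdot,y)$ be $\mathbf k(\cdot\mid y)$ conditioned on this set. The first inequality puts its support in $B$. The second lets us take $w=2\lambda^n\mathbf g$. The third gives, for every $x$,
$$\int b(x,y)\,dy\le\frac{2e^{-\eta n}}{\tilde{\mathbf f}(x)}\int_Q\mathbf k(x\mid y)\,\mathbf f(y)\,dy=2e^{-\eta n}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Only the upper bound remains. Let $Q_0=\{y\in Q:\|y\|^2\le0.34n\}$. By Propositions \ref{near} and \ref{middle}, the set $Q\setminus Q_0$ can be absorbed, say by a function $b_1$. Let $b_0(x,y)=2^{-n}$ if $x\in B$, $y\in Q_0$ and $\langle x,y\rangle\ge-n/250$, and let $b_0=0$ otherwise.

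On the support of $b_0$ we have $\|y-x\|^2\le(D+0.35)n$. So $b_0$ is dominated by a bounded function of $y-x$ whose integral is at most $(1+0.35/D)^{n/2}<2.5^{n/2}<\lambda^n$. If one of $x\in B$, $y\in Q$ is fixed and the other is uniformly random, then $\langle x,y\rangle$ has mean zero and variance $O(n)$. Also $|Q_0|/|Q|\to1$. Hence both marginals of $b=b_0+b_1$ tend to $1$, uniformly on $B$ and on $Q$. Finally,
$$\iint_{X\times Y}b\le2^{-n}|X||Y|+o(1)|X|.$$
After scaling both bodies to volume $1$, the hypotheses of Theorem \ref{Thm3} hold with $W\le n^C\lambda^n$ and $A\le n^{Cn}$. Thus $p(B,Q)\le n^C\lambda^n$.
\end{proof}

\section{Concluding Remarks}

Most work on Theorem \ref{old} since \cite{GMP,MU} has concerned the regularity of the pieces. M\'ath\'e, Noel and Pikhurko \cite{MNP} obtained pieces with small boundary, Unger, Varadarajan and Weilacher \cite{UVW} lowered their Borel complexity further, and Bowen, Kun and Sabok \cite{BKS} simplified and generalized the rounding of flows. In the approach of Laczkovich, the translations are words in a few generic vectors. Here such vectors serve only to correct a small imbalance between cosets, and the remaining translations are sampled from a transport. Sampling of this kind is the standard way to pass from fractional coverings to coverings \cite{AS}. The use of matrix concentration to preserve expansion comes from graph sparsification \cite{SS}, and the reserved pairs resemble the absorbers of extremal combinatorics. Rate distortion theory has also recently been applied to coverings of $\ell_p$ balls \cite{lp}. Coverings need only the first and third inequalities of Proposition \ref{oneD}. The second is the extra cost of a bijection.

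Equidecompositions of windows give bounded transports between cut-and-project patterns, provided that the translations lie in the projected lattice. We have been free to choose our translations, and our pieces are merely Borel, so our results do not bear on the conjecture of \cite{KS} about pattern equivariant transport. It would be interesting to know how few displacements are needed when the projection scheme is fixed in advance. We have also made no attempt to optimize the constants, and we obtain no new bound for the disk and the square. The correct power of $n$ in Theorem \ref{Thm1} remains open.

\end{document}
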